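\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bXi}{\boldsymbol{\Xi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Global solutions to subcritical quasilinear SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We renormalise scalar quasilinear equations of generalised KPZ type on the torus and prove that their solutions exist for all times. The result holds in every dimension, with matrix valued diffusion coefficients and local counterterms, for a class of Gaussian noises which covers the full subcritical regime. We also show that the local solutions of Furlan and Gubinelli never explode.
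\end{abstract}

\maketitle

\section{Introduction}

We construct global in time solutions to singular SPDEs of the form
\begin{equation}\label{eq:main}
\partial_t u-a(u):\nabla^2u=b(u):(\nabla u)^{\otimes2}+e(u)\cdot\nabla u+f(u)+g(u)\xi ,
\end{equation}
where $u$ is a real function on $\R_+\times\T^d$ and $\T=\R/2\pi\mathbb Z$. The model case is $\partial_tu-a(u)\Delta u=\xi$ with $\xi$ the space white noise on $\T^2$. For this equation Furlan and Gubinelli~\cite[Theorem~1]{FG} proved that the solutions of
\begin{equation}\label{eq:FG}
\partial_tu^\eps-a(u^\eps)\Delta u^\eps=\xi^\eps+\sigma_\eps\frac{a'(u^\eps)}{a(u^\eps)^2},
\end{equation}
with mollified noise $\xi^\eps$ and suitable constants $\sigma_\eps$, converge on a short random time interval. We remove the restriction on the time, and with it those on the dimension and on the roughness of the noise.

In~\eqref{eq:main} we take $a,b,e,f,g\in C^\infty_b(\R)$, that is, bounded with all their derivatives. The values of $a$ and $b$ are symmetric matrices, and $a\geqslant\lambda$ for some $\lambda>0$. Let $W$ be either a white noise on $\T^d$, in which case we set $\fd=d$, or a white noise on $\R\times\T^d$, in which case we set $\fd=d+2$ and measure lengths and multi-indices parabolically. The noise is $\xi=\cK*W$, where $\cK$ is a real distribution, even in $x$, such that
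\begin{equation}\label{eq:symbol}
|\partial^j\hat\cK(\omega)|\lesssim_j(1+|\omega|)^{q-|j|}\quad\text{for all }j,\qquad q=2-\alpha-\fd/2 .
\end{equation}
Thus $\xi$ has every regularity below $\alpha-2$. We assume
\begin{equation}\label{eq:range}
\max\{0,\,1-\fd/4\}<\alpha\leqslant1 .
\end{equation}
The condition $\alpha>0$ is subcriticality. The condition $\alpha>1-\fd/4$, which adds nothing when $\fd\geqslant4$, is the usual one for the variance of the terms quadratic in $\xi$ to be finite. It is imposed in the semilinear theory too~\cite{CH}; see~\cite{GHs} for what happens beyond it. By the full subcritical regime we mean~\eqref{eq:range}. It contains the space white noise on $\T^2$ and on $\T^3$, the space--time white noise on $\R\times\T$, and, for $d\geqslant2$, space--time noises of regularity arbitrarily close to $-2$.

Let $\psi$ be smooth, compactly supported, even in $x$ and of integral one. Let $\psi_\eps$ be its rescaling to length $\eps\in(0,1]$ and $\xi^\eps=\psi_\eps*\xi$.

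\begin{theorem}\label{th:main}
Assume~\eqref{eq:symbol} and~\eqref{eq:range}. There are deterministic functions $h^\eps\in C_b^\infty(\R)$, with $h^\eps(c)$ depending on the coefficients only through finitely many derivatives of $a,b,g$ at $c$, for which the following holds.

Let $(f^\eps)$ be a bounded deterministic family converging to $f$ in $C_b^\infty(\R)$, for instance $f^\eps=f$. Almost surely, for every $\theta\in(0,\alpha)$ and every family of smooth functions $u_0^\eps$ which is bounded in $C^\theta(\T^d)$ and converges uniformly to some $u_0$, the classical solutions of
\begin{multline}\label{eq:approx}
\partial_tu^\eps-a(u^\eps):\nabla^2u^\eps=b(u^\eps):(\nabla u^\eps)^{\otimes2}+e(u^\eps)\cdot\nabla u^\eps\\
+f^\eps(u^\eps)+g(u^\eps)\xi^\eps+h^\eps(u^\eps),\qquad u^\eps(0)=u_0^\eps,
\end{multline}
converge as $\eps\to0$, uniformly on $[0,T]\times\T^d$ for every $T<\infty$. They stay bounded in the parabolic H\"older spaces $\CC^\theta([0,T]\times\T^d)$ and $\CC^\beta([s,T]\times\T^d)$ for all $s>0$, $\beta<\alpha$.

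The limit $u$ does not depend on $\psi$ or on the approximations of $u_0$ and $f$. On bounded subsets of $C^\theta(\T^d)$ the map $u_0\mapsto u|_{[0,T]}$ is Lipschitz for the supremum norms, and
\[
\|u\|_{L^\infty([0,T]\times\T^d)}\leqslant2\|u_0\|_{L^\infty}+M_T
\]
for a random variable $M_T$ with finite moments of all orders.
\end{theorem}

For the white noise on $\T^2$ we compute the counterterm in Section~\ref{s:white}, and recover the one in~\eqref{eq:FG}. A separate argument shows that for~\eqref{eq:FG} no regularity beyond that assumed in~\cite{FG} is needed.

\begin{theorem}\label{th:C3}
Let $\xi$ be the white noise with zero average on $\T^2$ and $\sigma_\eps=\E|\nabla\Delta^{-1}\xi^\eps(0)|^2$. Let $a:\R\to[\lambda,1]$ be $C^3$ with its first three derivatives bounded by $1$. Let $2/3<\theta<1$ and let $u_0^\eps$ be smooth and convergent in $C^\theta(\T^2)$. Then almost surely the solutions of~\eqref{eq:FG} converge in $C([0,T];C^\theta)\cap C^{\theta/2}([0,T];B^0_{\infty,\infty})$ for every $T<\infty$.
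\end{theorem}

Here is the idea of the proof of Theorem~\ref{th:main}. Write
\[
\cN\varphi=\partial_t\varphi-a(\varphi):\nabla^2\varphi-b(\varphi):(\nabla\varphi)^{\otimes2},\qquad r_n=2^{-n}.
\]
We remove the noise one scale at a time by local changes of unknown
\[
\varphi_{n+1}=\varphi_n+V_{n+1}(\varphi_n),\qquad\varphi_n=u^\eps\text{ for large }n .
\]
They are chosen so that $\varphi_n$ is smooth at scale $r_n$ and, for any $\beta<\alpha$,
\begin{equation}\label{eq:idea}
|u^\eps-\varphi_n|+r_n^2|\cN\varphi_n|\lesssim r_n^\beta
\end{equation}
pointwise. The operator $\cN$ is scale invariant and cannot be treated as a perturbation of the heat operator, so we keep it intact and expand in the noise only. By~\eqref{eq:idea} the Krylov--Safonov estimate applies to $\varphi_n$. It restores at each step the smoothness needed for the next one, whatever the oscillation of the solution. The maximum principle, applied at the level of the $\varphi_n$, gives stability. The probabilistic input is a moment bound for sums of independent random variables.

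Earlier work on~\eqref{eq:main} falls into three groups.
\begin{itemize}
\item \emph{Local theory.} The range $\alpha>2/3$ was treated by Otto and Weber~\cite{OW}, Bailleul, Debussche and Hofmanov\'a~\cite{BDH} and in~\cite{FG}. Gerencs\'er and Hairer~\cite{GH} solve general subcritical equations, with counterterms which are not known to be local in general. In one space dimension locality was proved for space--time white noise in~\cite{Ge,BGN} and in the full subcritical regime by Bruned and Dotsenko~\cite{BD}. The convergence result of~\cite{BHK} assumes the convergence of certain non translation invariant models. For $\partial_tu-a(u)\Delta u=\xi$, a priori bounds on small solutions and the corresponding stochastic estimates are in~\cite{OSSW,LOTT}.

\item \emph{Global theory for semilinear equations.} After the results of~\cite{CFW,SZZ} for $\alpha$ close to $1$, Esquivel and Schwarzfischer~\cite{ES} proved non-explosion for the generalised parabolic Anderson model in the full subcritical regime. Sauer and Steele~\cite{SS} did the same for the generalised KPZ equation in one dimension. Both rely on a local theory which continues the solution as long as it is bounded. The quasilinear theories above do not provide this.

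\item \emph{Global theory for quasilinear equations.} The results we know of are one dimensional and use a special structure. Bruned, Gerencs\'er and Nadeem~\cite{BGN} reduce the equation with space--time white noise to an It\^o equation. Funaki and Xie~\cite{FX} treat a particular equation with a time independent noise.
\end{itemize}

Several ingredients of our proof come from elsewhere.
\begin{itemize}
\item The bound on $\|u\|_{L^\infty}$, by comparison with solutions started from constants, is the argument of~\cite{ES}.
\item Effective equations at discrete scales were introduced for singular SPDEs by Kupiainen~\cite{Ku}. Truncating the effective force at a finite order and localising its divergent part follows Duch~\cite{Du}; see~\cite{CF} for non-polynomial semilinear equations. Finite range decompositions are standard in constructive field theory~\cite{BGM}, and the separate treatment of means and fluctuations is also the basis of~\cite{LOTT}.
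\item Our parametrix evaluates a constant coefficient solution at a variable value of the coefficient. This is the parametric Ansatz of~\cite{OW,FG,GH}.
\end{itemize}
What is new is the renormalisation group around the nonlinear operator $\cN$ and its combination with the regularity theory of $\cN$. To our knowledge, for $d\geqslant2$ and small $\alpha$ even the local in time part of Theorem~\ref{th:main} is new. We do not treat systems or unbounded coefficients, and in the semilinear case the pathwise results of~\cite{ES,SS} allow noises outside our class.

Section~\ref{s:tools} contains the analytic tools and Section~\ref{s:ansatz} the changes of unknown. The deterministic estimates are proved in Section~\ref{s:global}. In Section~\ref{s:renorm} we choose the counterterm, prove the stochastic estimates and deduce Theorem~\ref{th:main}. Section~\ref{s:white} is devoted to the white noise on $\T^2$. Appendix~\ref{s:app} collects the classical results which we use.

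\medskip
\paragraph{Notations}
For $z=(t,x)\in\R^{1+d}$ let $|z|=|t|^{1/2}+|x|$, $r\cdot z=(r^2t,rx)$, $Q_r(z)=(t-r^2,t]\times B_r(x)$ and $Q_r=Q_r(0)$. Functions on the torus are seen as periodic functions. We denote by $\CC^s$ the parabolic Besov space $B^s_{\infty,\infty}(\R^{1+d})$, with the usual H\"older norm if $s>0$ is not an integer, and by $\pi_j$ a smooth Fourier cutoff to parabolic frequencies $\lesssim2^j$. With $\|v\|_{s,n}=\|z\mapsto v(r_n\cdot z)\|_{\CC^s}$ we set
\[
\|v\|_{X_n}=\|v\|_{7/2,n},\qquad\|v\|_{Y_n}=r_n^2\|v\|_{3/2,n},\qquad
\|v\|_{Y_n^-}=\sup_{j\geqslant n}r_j^2\|\pi_jv\|_{L^\infty}.
\]
The last norm is equivalent to $r_n^2\|v\|_{-2,n}$, and we only apply it to bounded continuous functions. For $m\geqslant n$,
\begin{equation}\label{eq:scaling}
\begin{gathered}
\|v\|_{X_m}\leqslant\|v\|_{X_n}\leqslant(r_n/r_m)^{7/2}\|v\|_{X_m},\\
(r_n/r_m)^2\|v\|_{Y_m}\leqslant\|v\|_{Y_n}\leqslant(r_n/r_m)^{7/2}\|v\|_{Y_m}.
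\end{gathered}
\end{equation}
For a time interval $I$, the spaces $X_n(I)$ and $Y_n(I)$ consist of restrictions to $I\times\R^d$ and carry the quotient norms. Fr\'echet derivatives are denoted by $\D$. Constants depend on the coefficients only through $\lambda$ and the suprema of the coefficients and their derivatives. In particular \emph{they are unchanged if all the coefficients are translated}, $a\mapsto a(c+\cdot)$ and so on.

\section{Nonlinear parametrices}\label{s:tools}

In this section we invert the linearised equation up to a smoothing operator. Given functions $\vartheta(c,z)$ and $\varphi(z)$, we write $\vartheta(\varphi)$ for $z\mapsto\vartheta(\varphi(z),z)$.

\begin{lemma}[Composition estimate]\label{l:comp}
Let $s\in[-2,7/2]$ and let $c\mapsto\vartheta(c)$ be smooth with values in $\CC^s\cap C_b$. If $\|\varphi\|_{X_n}\leqslant k$ and $\|v_1\|_{X_n},\dots,\|v_j\|_{X_n}\leqslant1$, then
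\[
\|\D^j[\vartheta(\varphi)](v_1,\dots,v_j)\|_{s,n}\lesssim_{j,k}\sum_{l\leqslant j+6}\int_{|c|\leqslant k+1}\|\partial_c^l\vartheta(c)\|_{s,n}\dd c .
\]
\end{lemma}

\begin{proof}
By scaling let $n=0$. The derivative equals $(\partial_c^j\vartheta)(\varphi)v_1\cdots v_j$ and $\CC^{7/2}$ acts on $\CC^s$ by multiplication, so we can take $j=0$. Multiply $\vartheta$ by a cutoff in $c$ equal to $1$ on $[-k,k]$ and supported in $[-k-1,k+1]$. Fourier inversion in $c$ gives $\vartheta(\varphi)=(2\pi)^{-1}\int\exp(\mathrm i\omega\varphi)\hat\vartheta(\omega)\dd\omega$. Now $\|\exp(\mathrm i\omega\varphi)\|_{\CC^{7/2}}\lesssim_k(1+|\omega|)^4$, while $(1+|\omega|)^6\|\hat\vartheta(\omega)\|_{\CC^s}$ is bounded by the right hand side.
\end{proof}

\subsection{States and functionals}

A \emph{state} is a triple $\Phi=(\varphi,\mu,\zeta)$ with $\varphi\in\CC^{7/2}$, $\mu\in\R$ and $\zeta\in C_b^\infty(\R;\CC^{3/2})$. States need not be periodic. We set
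\[
E(\Phi)=\cN\varphi-\mu\,e(\varphi)\cdot\nabla\varphi-\zeta(\varphi).
\]
The component $\zeta$ will hold the part of the forcing which has not been removed yet. The equation of interest has $\mu=1$. We let $\mu$ vary so that $E$ commutes with the \emph{reflection} $(x,\mu)\mapsto(-x,-\mu)$.

A \emph{weight} is a sequence $\sw=(\sw_j)_{j\geqslant0}$ in $[1,\infty)$. Let $\cS_n^\sw$ be the Banach space of states with finite norm
\[
\|\Phi\|_{\cS_n^\sw}=\|\varphi\|_{X_n}+r_n|\mu|+\sup_{j,c}\sw_j^{-1}\|\partial_c^j\zeta(c)\|_{Y_n}.
\]
A \emph{functional} is a map $H$ from states to a normed space $\mathcal Y$, smooth on every $\cS_n^\sw$, for which all the seminorms
\[
|H|_{k,\sw}=\max_{j\leqslant k}\ \sup_{\|\Phi\|_{\cS_n^\sw}\leqslant k}\|\D^jH(\Phi)\|
\]
are finite. They increase with $k$ and $\sw$. We write $H:\cS_n\to\mathcal Y$ to indicate the norms which are used. A sequence of functionals is \emph{uniformly bounded} if each seminorm is bounded along it. For example $E:\cS_n\to Y_n$ is uniformly bounded in $n$: the rescaling $\Phi\mapsto(\varphi(r_n\cdot{}),r_n\mu,r_n^2\zeta(c,r_n\cdot{}))$ reduces this to $n=0$, where Lemma~\ref{l:comp} applies.

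A function valued functional has \emph{range} $r$ if $H(\Phi)(z)$ depends on $\varphi$ and $\zeta(c,\cdot)$ only through their restrictions to the backward cylinder $Q_r(z)$. Ranges add up under composition and are preserved by $\D$.

\subsection{The linearised equation}

Define $L(\Phi)v=\D E(\Phi)(v,0,0)$. Then
\[
L(\Phi)v=\partial_tv-a(\varphi):\nabla^2v-l_1(\Phi)\cdot\nabla v-l_0(\Phi)v
\]
for functionals $l_0,l_1$ with values in $\CC^{3/2}$.

\begin{lemma}\label{l:param}
There are linear operators $G_n(\Phi):\CC^{3/2}\to\CC^{7/2}$ and $R_n(\Phi):\CC^{3/2}\to\CC^{3/2}$ with
\[
L(\Phi)G_n(\Phi)=1-R_n(\Phi),
\]
such that the operator valued functionals
\begin{gather*}
G_n:\cS_n\to\mathcal L(Y_n,X_n),\qquad R_n:\cS_n\to\mathcal L(Y_n^-,Y_n),\\
G_n-G_{n+1}:\cS_n\to\mathcal L(Y_n^-,X_n)
\end{gather*}
are uniformly bounded. The expressions $G_n(\Phi)v$ and $R_n(\Phi)v$ have range $4r_n$ in both $\Phi$ and $v$, and commute with space--time translations and with the reflection.
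\end{lemma}

\begin{proof}
Let $\chi$ be smooth, even in $x$, supported in $\{|z|<1\}$ and equal to $1$ near $0$. Let $K_n(c)$ be the heat kernel of $\partial_t-a(c):\nabla^2$ multiplied by $\chi(r_n^{-1}\cdot z)$. Set
\[
P_n(\Phi)v=\vartheta(\varphi),\quad\text{where }\vartheta(c)=K_n(c)*v,
\]
and define
\[
S_n=1-LP_n,\qquad G_n=P_n(1+S_n+S_n^2+S_n^3),\qquad R_n=S_n^4 .
\]
The identity, the range and the symmetries follow at once. For the bounds we can take $n=0$ by scaling. All the bounds below are meant as bounds on functionals of $\Phi$.

Let $s\in[-2,3/2]$. Convolution with $\partial_c^jK_0(c)$ gains two derivatives, so $P_0$ is bounded from $\CC^s$ to $\CC^{s+2}$ by Lemma~\ref{l:comp}. We have $(\partial_t-a(c):\nabla^2)\vartheta(c)=v-\varrho(c)*v$ with $\varrho(c)$ smooth and compactly supported. By the chain rule
\[
S_0v=(\varrho*v)(\varphi)+\sum_{j\leqslant2,\ l\leqslant1}p_{jl}(\Phi)\cdot(\partial_c^j\nabla^l\vartheta)(\varphi),
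\]
where the $p_{jl}$ are polynomials in $a(\varphi),\nabla\varphi,\nabla^2\varphi,\partial_t\varphi,l_0,l_1$, and so are functionals with values in $\CC^{3/2}$. The other factors are bounded in $\CC^{s+1}$, and $s+1>-3/2$. Hence $S_0$ is bounded from $\CC^s$ to $\CC^{(s+1)\wedge3/2}$. This gives the bounds on $G_0$ and $R_0$.

The kernel $K_0(c)-K_1(c)$ is smooth. Therefore $P_0-P_1$ is bounded from $\CC^{-2}$ to $\CC^{7/2}$, and $S_0-S_1=-L(P_0-P_1)$ is bounded from $\CC^{-2}$ to $\CC^{3/2}$. The last bound now follows from
\[
P_0S_0^j-P_1S_1^j=(P_0-P_1)S_1^j+\sum_{l<j}P_0S_0^l(S_0-S_1)S_1^{j-l-1}.\qedhere
\]
\end{proof}

\section{Multiscale Ansatz}\label{s:ansatz}

This section and the next one are deterministic. Fix an integer $N>7/\alpha$. Our \emph{data} are functions $\Xi_0(c,z)$ and $\Xi_n^i(c,z)$, for $n\geqslant1$ and $1\leqslant i\leqslant N$. They belong to $C_b^\infty$, are periodic in $x$, and vanish for $n$ larger than some $J$. No estimate will depend on $J$. Later $\Xi^1_n$ will be the noise at scale $r_n$, and $\Xi_n^i$ for $i\geqslant2$ the counterterm of order $i$ at that scale. Set
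\[
\zeta_n=\Xi_0+\sum_{1\leqslant m\leqslant n}\sum_{i\leqslant N}\Xi_m^i .
\]
The equation to be solved is
\begin{equation}\label{eq:det}
E(u,1,\zeta_\infty)=0 .
\end{equation}

We look for effective forces $F_n$ and changes of variables $\Phi\mapsto\Phi+\bV_n(\Phi)$ which turn $E-F_n$ into $E-F_{n-1}$, up to terms of order $N+1$. By induction on $i$, and for all $n$ at once, define functionals of $\Phi=(\varphi,\mu,\zeta)$ by
\begin{equation}\label{eq:rec}
\begin{aligned}
B_n^i&=\Xi_n^i(\varphi)+\Lambda_n^i,&\qquad A_n^i&=\sum_{m>n}B_m^i,\\
F_{n-1}^i&=B_n^i+R_nA_n^i,& V_n^i&=G_nA_n^i-G_{n+1}A_{n+1}^i,
\end{aligned}
\end{equation}
and $\bV_n^i=(V_n^i,0,\Xi_n^i)$, where $n\geqslant1$ and
\begin{multline}\label{eq:Lambda}
\Lambda_n^i=\sum_{j\geqslant1}\frac1{j!}\sum_{i_0+\dots+i_j=i}\D^jF_n^{i_0}(\bV_n^{i_1},\dots,\bV_n^{i_j})\\
-\sum_{j\geqslant2}\frac1{j!}\sum_{i_1+\dots+i_j=i}\D^jE(\bV_n^{i_1},\dots,\bV_n^{i_j}).
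\end{multline}
Everything is evaluated at the same state $\Phi$. All the indices $i_l$ are at least $1$, so $\Lambda_n^1=0$ and $\Lambda_n^i$ involves only lower orders. The functionals $B_n^i,\bV_n^i,F^i_{n-1}$ vanish for $n>J$. We put $F_n=\sum_iF_n^i$, $V_n=\sum_iV_n^i$, $\bV_n=\sum_i\bV_n^i$, and define the truncation error
\begin{equation}\label{eq:Psi}
\Psi_n(\Phi)=(E-F_n)(\Phi+\bV_n(\Phi))-(E-F_{n-1})(\Phi).
\end{equation}

Passing from one order to the next multiplies ranges by a bounded factor. Hence there is an integer $\ell=\ell(N)$ such that $B_n^i,V_n^i,F_n^i,F_{n-1}^i$ and $\Psi_n$ have range $\sqrt\ell\,r_n$. Their value at $z$ depends on the data only through the restrictions of $(\Xi_m^j)_{m\geqslant n}$ to $Q_{\sqrt\ell r_n}(z)$. The construction commutes with translations and with the reflection, when these act on both the state and the data.

\begin{definition}
The \emph{enhanced noise} associated with the data is the collection $\bXi=(\Xi_0,(F_n^i,\bV_n^i)_{n\geqslant0,\,i\leqslant N})$, where $\bV_0^i=0$. We measure enhanced noises and their differences with
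\[
\|\bXi\|_{\beta,k,\sw}=\|(0,0,\Xi_0)\|_{\cS_0^\sw}+\sup_{n,i}r_n^{-i\beta}\bigl(|F_n^i|_{k,\sw}+|\bV_n^i|_{k,\sw}\bigr),
\]
where $F_n^i:\cS_n\to Y_n$ and $\bV_n^i:\cS_n\to\cS_n^\sw$.
\end{definition}

\begin{lemma}\label{l:trunc}
Let $k\geqslant N+2$, $Z\geqslant1$, $\|\bXi\|_{\beta,k,\sw}\leqslant Z$, and suppose that $\delta_n:=Zr_n^\beta\leqslant1/N$. On the ball of radius $k/12$ of $\cS_n^\sw$ we have
\[
\|\Psi_n\|_{Y_n}+\|\D\Psi_n\|_{\mathcal L(\cS^\sw_n,Y_n)}\lesssim_{k,\sw}\delta_n^{N+1}.
\]
If $\tilde\bXi$ satisfies the same bound and $\|\bXi-\tilde\bXi\|_{\beta,k,\sw}\leqslant\eta^2$, then on that ball
\[
\|\Psi_n-\tilde\Psi_n\|_{Y_n}\lesssim_{k,\sw}\eta\,\delta_n^{1+N/2}.
\]
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ let $F_n^{[\tau]}=\sum_i\tau^iF_n^i$ and $\bV_n^{[\tau]}=\sum_i\tau^i\bV_n^i$, and define $\Psi_n^{[\tau]}$ from them as in~\eqref{eq:Psi}. By Lemma~\ref{l:param},
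\[
LV_n^i=A_n^i-R_nA_n^i-A_{n+1}^i+R_{n+1}A_{n+1}^i=F_n^i-R_nA_n^i .
\]
We have $\Psi_n^{[0]}=0$, and for $1\leqslant i\leqslant N$ the Taylor coefficient of $\tau^i$ in $\Psi_n^{[\tau]}$ is
\[
LV_n^i-\Xi_n^i(\varphi)-\Lambda_n^i-F_n^i+F_{n-1}^i=-R_nA_n^i-B_n^i+F_{n-1}^i=0 .
\]
Thus $\Psi_n=\frac1{N!}\int_0^1(1-\tau)^N\partial_\tau^{N+1}\Psi_n^{[\tau]}\dd\tau$. The points $\Phi+\bV_n^{[\tau]}(\Phi)$ stay in the ball of radius $k$. The $j$-th derivatives in $\tau$ of $F_n^{[\tau]}$ and $\bV_n^{[\tau]}$ have seminorm $\lesssim\delta_n^j$, and $\partial_\tau^{N+1}F^{[\tau]}_{n-1}=0$. The chain rule gives the first bound.

Since $2^{7/2}<12$, our ball is contained in the ball of radius $k$ of $\cS^\sw_{n-1}$. Hence~\eqref{eq:Psi} gives directly $\|\Psi_n-\tilde\Psi_n\|_{Y_n}\lesssim\eta^2\delta_n$. The second bound is the geometric mean of this one and the first.
\end{proof}

\section{Global wellposedness}\label{s:global}

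We now show that a bound on the supremum of a solution controls its regularity and its stability, on time intervals of any length. Fix $\beta\in(7/N,\alpha)$, $\theta\in(0,\beta]$, a weight $\sw$ and $M\geqslant1$. In this section constants $C$ may depend on these parameters and on the coefficients. Constants $C'$ may depend also on the numbers $Z,U,T$ below.

\begin{theorem}\label{th:det}
There is an integer $k=k(M)$ with the following property. Let $Z\geqslant1$ and $\|\bXi\|_{\beta,k,\sw}\leqslant Z$. Let $u$ be a smooth solution of~\eqref{eq:det} on $[0,T]\times\T^d$ with $|u|\leqslant M$, and let the $\theta$-H\"older seminorm of $u(0)$ be at most $U$.
\begin{enumerate}[\upshape(i)]
\item For $t\leqslant T\wedge(CZ)^{-2/\beta}$,
\[
\|u(t)-u(0)\|_{L^\infty}\leqslant C(U+U^2)t^{\theta/2}+CZt^{\beta/2}.
\]
\item $\|u\|_{\CC^\theta([0,T]\times\T^d)}\leqslant C'$, and $\|u\|_{\CC^\beta([s,T]\times\T^d)}\leqslant C'(s)$ for $s>0$.
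\item If $\tilde\bXi,\tilde u$ satisfy the same assumptions, then
\[
\|u-\tilde u\|_{L^\infty([0,T]\times\T^d)}\leqslant C'\bigl(\|u(0)-\tilde u(0)\|_{L^\infty}+\|\bXi-\tilde\bXi\|_{\beta,k,\sw}^{1/2}\bigr).
\]
\end{enumerate}
\end{theorem}

\subsection{The solution at scale $r_n$}

By Lemma~\ref{l:KS} and scaling there is $M_1=M_1(M)$ such that, for all $n$, all $s\leqslant t$ and all $\varphi\in X_n([s-r_n^2,t])$,
\begin{equation}\label{eq:restore}
|\varphi|\leqslant M+1,\quad\|\cN\varphi\|_{Y_n([s-r_n^2,t])}\leqslant1\quad\Longrightarrow\quad\|\varphi\|_{X_n([s,t])}\leqslant M_1 .
\end{equation}
We fix an integer $k\geqslant12(M_1+N+5)$ and set
\[
\delta_n=Zr_n^\beta,\qquad t_n=3\ell r_n^2,\qquad I_n=[t_n,T],\qquad I_n^*=[t_n/2,T].
\]
Thus $I_n\subset I_n^*\subset I_{n+1}$. Let $\chi_n(t)=\chi(t/(\ell r_{n+1}^2))$, where now $\chi$ is a smooth function equal to $0$ on $(-\infty,4]$ and to $1$ on $[5,\infty)$. In units of $\ell r_{n+1}^2$ the times $t_{n+1}$, $t_n/2$, $t_n$ are $3$, $6$, $12$, and the functionals $V_{n+1},F_{n+1},F_n,\Psi_{n+1}$ look at most one unit into the past.

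\begin{lemma}\label{l:scales}
There is $\delta_*>0$, with the same dependences as $C$, such that the following holds. For every $n$ with $\delta_n\leqslant\delta_*$ and $t_n<T$ there is a function $\varphi_n$ on $I_{n+1}\times\T^d$, equal to $u$ if $n$ is large, such that $\Phi_n=(\varphi_n,1,\zeta_n)$ satisfies
\begin{gather}
\varphi_n+\chi_nV_{n+1}(\Phi_n)=\varphi_{n+1}\quad\text{on }I_{n+1},\label{eq:fix}\\
\cN\varphi_n=e(\varphi_n)\cdot\nabla\varphi_n+\zeta_n(\varphi_n)+F_n(\Phi_n)-\sum_{m\geqslant n}\Psi_{m+1}(\Phi_m)\quad\text{on }I_n^*,\label{eq:eff}
\end{gather}
and
\begin{gather}
\|\varphi_n\|_{X_{n+1}(I_{n+1})}\leqslant M_1+1,\qquad\|\varphi_n\|_{X_n(I_n)}\leqslant M_1,\label{eq:smooth}\\
\|u-\varphi_n\|_{L^\infty(I_n^*)}+\|\cN\varphi_n\|_{Y_n(I_n^*)}\leqslant C\delta_n .\label{eq:close}
\end{gather}
\end{lemma}

\begin{proof}
By~\eqref{eq:scaling},
\begin{equation}\label{eq:zeta}
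\|(0,0,\zeta_n)\|_{\cS_n^\sw}\leqslant N\sum_{m\leqslant n}(r_n/r_m)^2Zr_m^\beta\leqslant C\delta_n .
\end{equation}
So, for $\delta_*$ small, Lemma~\ref{l:trunc} at level $n+1$ applies to all the states $(\varphi,1,\zeta_n)$ with $\|\varphi\|_{X_{n+1}}\leqslant M_1+2$. We evaluate functionals on functions given on $I_{n+1}$ by extending these functions. On the support of $\chi_n$ and up to time $T$ the result does not depend on the extension, and the bounds on a functional and on its derivative pass to the quotient norms.

We argue by downward induction. For large $n$ the function $\varphi_n=u$ satisfies~\eqref{eq:fix} and~\eqref{eq:eff}. It satisfies~\eqref{eq:smooth} by~\eqref{eq:restore}, since $\|\cN u\|_{Y_n([0,T])}\to0$, and~\eqref{eq:close} by the estimate of~\eqref{eq:eff} given below.

Suppose that $\varphi_m$ has been constructed for all $m>n$. On the ball of radius $M_1+1$ of $X_{n+1}(I_{n+1})$, the map $\varphi\mapsto\chi_nV_{n+1}(\varphi,1,\zeta_n)$ has norm and Lipschitz constant at most $C\delta_n$. For $\delta_*$ small,~\eqref{eq:fix} therefore has a unique solution in this ball. It is periodic by uniqueness, and on $I_{n+1}$
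\[
|u-\varphi_n|\leqslant\sum_{m\geqslant n}|\varphi_{m+1}-\varphi_m|\leqslant C\delta_n .
\]
Where $\chi_n=1$ we have $\Phi_{n+1}=\Phi_n+\bV_{n+1}(\Phi_n)$. Hence~\eqref{eq:Psi} gives
\[
(E-F_n)(\Phi_n)=(E-F_{n+1})(\Phi_{n+1})-\Psi_{n+1}(\Phi_n)\quad\text{on }I_n^*,
\]
which together with~\eqref{eq:eff} at level $n+1$ is~\eqref{eq:eff} at level $n$.

In $Y_n(I_n^*)$ the first term on the right of~\eqref{eq:eff} is bounded by $Cr_n\leqslant C\delta_n$. The next two are bounded by $C\delta_n$, by~\eqref{eq:zeta} and the bound on $\bXi$. By~\eqref{eq:scaling} and Lemma~\ref{l:trunc}, the sum is bounded by
\[
C\sum_{m\geqslant n}(r_n/r_m)^{7/2}\delta_m^{N+1}\leqslant C\delta_n .
\]
This proves~\eqref{eq:close}. The constant was obtained from~\eqref{eq:smooth} alone, so it does not grow along the induction. Choose $\delta_*$ so that $C\delta_*\leqslant1$. Since $t_n-r_n^2\geqslant t_n/2$, the second bound in~\eqref{eq:smooth} follows from~\eqref{eq:restore}.
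\end{proof}

Let $n_0$ be the least $n$ with $\delta_n\leqslant\delta_*$. After decreasing $\delta_*$ we have $(CZ)^{-2/\beta}\leqslant t_{n_0}\leqslant1$.

\subsection{Regularity and stability}

\begin{proof}[Proof of Theorem~\ref{th:det}]
(i) We prove the bound for all $t\leqslant T\wedge t_{n_0}$. Let $u_*$ be a mollification of $u(0)$ at length $\sqrt t$, so that
\[
|u_*-u(0)|\leqslant CUt^{\theta/2},\qquad|\nabla^2u_*|+|\nabla u_*|^2\leqslant C(U+U^2)t^{\theta/2-1}.
\]
Take $n$ with $t_n<t$. At a spatial maximum of $\varphi_n-u_*$ we have $\nabla\varphi_n=\nabla u_*$ and $\nabla^2\varphi_n\leqslant\nabla^2u_*$, and similarly at a minimum. By~\eqref{eq:close}, the function $s\mapsto\|\varphi_n(s)-u_*\|_{L^\infty}$ therefore grows on $I_n$ at rate at most $C(U+U^2)t^{\theta/2-1}+Cr_n^{-2}\delta_n$. Using~\eqref{eq:close} again, with $s=t_{n-1}\wedge t$ we get
\[
\|u(s)-u_*\|_{L^\infty}\leqslant\|u(t_n)-u_*\|_{L^\infty}+C(U+U^2)t^{\theta/2-1}(s-t_n)+C\delta_n .
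\]
Summing over the $n$ with $t_n<t$ gives the claim, because their $\delta_n$ add up to at most $CZt^{\beta/2}$.

(ii) Fix $z=(t,x)$ with $t>0$ and let $\omega_n=\osc_{Q_{r_n}(z)}u$. If $n\geqslant n_0$ and $t\geqslant t_{n-1}$, then Lemma~\ref{l:KS} and~\eqref{eq:close} give, on $Q_{r_n/2}(z)$,
\begin{equation}\label{eq:grad}
r_n|\nabla\varphi_n|+r_n^2|\nabla^2\varphi_n|+r_n^2|\partial_t\varphi_n|\leqslant C(\omega_n+\delta_n).
\end{equation}
Hence $\omega_{n+j}\leqslant C2^{-j}\omega_n+C\delta_n$ for every $j\geqslant1$. As $\beta<1$ we can fix $j$ with $C2^{-j}\leqslant2^{-j\beta-1}$. Iterating,
\begin{equation}\label{eq:camp}
\omega_m\leqslant C(r_m/r_n)^\beta(\omega_n+\delta_n),\qquad m\geqslant n .
\end{equation}
Now let $n$ be the least integer $\geqslant n_0+2$ with $t_{n-1}\leqslant t$. We claim that $|u(z)-u(z')|\leqslant C'(r_n\vee|z-z'|)^\theta$ for every $z'$ with time in $[0,t]$. If $n=n_0+2$ this follows from $|u|\leqslant M$. Otherwise $t<t_{n-2}\leqslant t_{n_0}$, and it follows from (i) and the regularity of $u(0)$. In particular $\omega_n\leqslant C'r_n^\theta$, and~\eqref{eq:camp} handles the distances below $r_n$. This proves the $\CC^\theta$ bound. For $t\geqslant s$ the length $r_n$ is bounded from below, and~\eqref{eq:camp} gives the $\CC^\beta$ bound. Going back to~\eqref{eq:grad} we also obtain, for all $n\geqslant n_0$,
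\begin{equation}\label{eq:small}
|\nabla\varphi_n|^2+|\nabla^2\varphi_n|\leqslant C'r_n^{\theta-2}\quad\text{on }I_{n-1}.
\end{equation}

(iii) Let $\eta>0$ satisfy $\|\bXi-\tilde\bXi\|_{\beta,k,\sw}\leqslant\eta^2$. We can assume $\eta\leqslant1$, since $|u-\tilde u|\leqslant2M$. Set
\[
y(t)=\eta+\|u-\tilde u\|_{L^\infty([0,t]\times\T^d)},\qquad w_n=\varphi_n-\tilde\varphi_n .
\]
The difference $w_n$ solves the linear equation
\begin{equation}\label{eq:lin}
\partial_tw_n-a(\varphi_n):\nabla^2w_n-p_1\cdot\nabla w_n-p_0w_n=\cN\varphi_n-\cN\tilde\varphi_n ,
\end{equation}
where $p_1=b(\varphi_n)(\nabla\varphi_n+\nabla\tilde\varphi_n)$ and
\[
p_0=\int_0^1\bigl[a'(\tilde\varphi_n+\tau w_n):\nabla^2\tilde\varphi_n+b'(\tilde\varphi_n+\tau w_n):(\nabla\tilde\varphi_n)^{\otimes2}\bigr]\dd\tau .
\]
We claim that there are $M_2\geqslant1$ and $\delta_{**}\in(0,\delta_*]$, with the same dependences as $C$, such that for $\delta_n\leqslant\delta_{**}$ and $t_n<t\leqslant T$,
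\begin{gather}
\|w_n\|_{X_n([t_n,t])}\leqslant M_2\,y(t),\label{eq:w1}\\
\|w_n-(u-\tilde u)\|_{L^\infty([t_n/2,t])}+\|\cN\varphi_n-\cN\tilde\varphi_n\|_{Y_n([t_n/2,t])}\leqslant CM_2\delta_n\,y(t).\label{eq:w2}
\end{gather}
Fix $t$. The functionals only look into the past, so we may restrict~\eqref{eq:fix} and~\eqref{eq:eff} to times at most $t$. For large $n$ we have $w_n=u-\tilde u$, and the contribution of its derivatives to the $X_n$ norm tends to zero. Since $y(t)>0$,~\eqref{eq:w1} holds for all large $n$, provided $M_2$ exceeds the norm of the extension operator.

Suppose that~\eqref{eq:w1} holds at all levels above $n$. For $m\geqslant n$, subtracting the two equations~\eqref{eq:fix} gives, in the norm of $X_{m+1}([t_{m+1},t])$,
\[
\|w_m-w_{m+1}\|\leqslant C\delta_m(\|w_m\|+\eta).
\]
For $\delta_{**}$ small it follows that $\|w_m\|\leqslant3M_2y(t)$ and $\|w_m-w_{m+1}\|\leqslant CM_2\delta_my(t)$. Summing over $m$ bounds the first term of~\eqref{eq:w2}. Next subtract the two equations~\eqref{eq:eff}. The first three terms contribute $CM_2\delta_ny(t)$. By Lemma~\ref{l:trunc} the truncation errors contribute
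\[
CM_2\,y(t)\sum_{m\geqslant n}(r_n/r_m)^{7/2}\delta_m^{1+N/2}\leqslant CM_2\delta_n\,y(t),
\]
because $N\beta>7$. This proves~\eqref{eq:w2}. After rescaling by $r_n$, the coefficients of~\eqref{eq:lin} are bounded in $\CC^{3/2}$ by~\eqref{eq:smooth}. The Schauder estimate and~\eqref{eq:w2} give
\[
\|w_n\|_{X_n([t_n,t])}\leqslant C_0(1+M_2\delta_n)\,y(t)
\]
with $C_0$ independent of $M_2$. Taking $M_2\geqslant2C_0$ and $\delta_{**}\leqslant1/M_2$ closes the induction.

Let now $t_{n-1}\leqslant s\leqslant t\leqslant T\wedge(s+r_n^2)$. By~\eqref{eq:small},~\eqref{eq:w1} and~\eqref{eq:w2}, both $p_0w_n$ and the right hand side of~\eqref{eq:lin} are bounded on $[s,t]$ by $C'r_n^{\theta-2}y(t)$. The maximum principle and~\eqref{eq:w2} yield
\[
y(t)\leqslant y(s)+C'r_n^\theta y(t).
\]
Fix $n_1$ with $\delta_{n_1}\leqslant\delta_{**}$ and $C'r_{n_1}^\theta\leqslant1/2$. For $n\geqslant n_1$ each such step multiplies $y$ by at most $\exp(2C'r_n^\theta)$. For $n>n_1$ we cover $[t_{n-1},t_{n-2}]$ by $36\ell$ steps of level $n$, and we cover $[t_{n_1-1},T]$ by at most $1+Tr_{n_1}^{-2}$ steps of level $n_1$. Since $\sum_nr_n^\theta<\infty$ and $y$ is continuous at $0$, we conclude that $y(T)\leqslant C'y(0)$.
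\end{proof}

\section{Renormalization}\label{s:renorm}

It remains to produce data whose enhanced noises converge. Fix $T$. In the space--time case we replace $W$, in the definition of the fields $\xi_n$ with $n\geqslant1$ below, by the periodic extension of its restriction to the times $|t|\leqslant T+\ell+2$. Since all ranges are finite, this changes neither these fields on $[0,T]$ nor the counterterms. In both cases $W$ now lives on a compact torus. Constants may depend on $T$.

\subsection{Stochastic estimates}

A sequence of smooth kernels $(\cK_n)_{n\geqslant1}$ is \emph{$\alpha$-admissible} if only finitely many are nonzero, each $\cK_n$ is even in $x$, has integral zero and is supported in $\{|z|\leqslant r_n\}$, and
\begin{equation}\label{eq:adm}
|\partial^j\cK_n|\leqslant C_j\,r_n^{\alpha-2-\fd/2-|j|}\quad\text{for all }j .
\end{equation}
Given such a sequence we put $\xi_n=\cK_n*W$ and choose the data recursively:
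\begin{equation}\label{eq:data}
\Xi_n^1(c,z)=g(c)\xi_n(z),\qquad\Xi_n^i(c)=-\E\bigl[\Lambda_n^i(c,0,0)(0)\bigr]\quad(2\leqslant i\leqslant N).
\end{equation}
Here $(c,0,0)$ is the state whose first component is the constant $c$.

For a random functional we write $H=O_m(\delta)$ if, for all $k$, $\sw$, $p<\infty$ and $\kappa>0$, the seminorm $|H|_{k,\sw}$ is dominated by a random variable of $L^p$ norm at most $Cr_m^{-\kappa}\delta$. The constant must be uniform in the scale indices, and depend on the kernels only through the $C_j$. The same notation is used for random or deterministic numbers.

\begin{theorem}\label{th:stoch}
Let $\alpha$ satisfy~\eqref{eq:range} and let $(\cK_n)$ be $\alpha$-admissible. For every $i\leqslant N$, the functionals $F_n^i:\cS_n\to Y_n$ and $V_n^i:\cS_n\to X_n$ are $O_n(r_n^{i\alpha})$. Moreover
\begin{equation}\label{eq:databound}
\|\xi_n\|_{Y_n}=O_n(r_n^\alpha),\qquad\sup_c|\partial_c^j\Xi_n^i(c)|=O_n(r_n^{i\alpha-2})\quad(i\geqslant2,\ j\geqslant0).
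\end{equation}
\end{theorem}

\begin{proof}
The Gaussian variable $\partial^j\xi_n(z)$ has standard deviation $\lesssim r_n^{\alpha-2-|j|}$. The Sobolev embedding at scale $r_n$, with a large integrability exponent, gives the bound on $\xi_n$. We prove the other statements by induction on $i$.

\emph{Step 1: $B_n^i$ at its own scale.} Given $\sw$ and $\kappa$, the bounds~\eqref{eq:databound} at lower orders provide a deterministic weight $\sw'\geqslant\sw$ such that, for $j<i$, the seminorms of $\bV_n^j:\cS_n\to\cS_n^{\sw'}$ are $\lesssim r_n^{j\alpha-\kappa}$ in every $L^p$. The Leibniz rule and H\"older's inequality in~\eqref{eq:Lambda} then show that $\Lambda_n^i:\cS_n\to Y_n$ is $O_n(r_n^{i\alpha})$. In particular, for $i\geqslant2$, the function $\Xi_n^i$ is well defined and smooth, and its derivatives at $c=0$ obey~\eqref{eq:databound}. Translating the coefficients by $c$ translates the whole construction and does not affect the constants. Hence~\eqref{eq:databound} holds uniformly in $c$. By Lemma~\ref{l:comp},
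\begin{equation}\label{eq:B}
B_n^i:\cS_n\to Y_n\quad\text{is}\quad O_n(r_n^{i\alpha}).
\end{equation}

\emph{Step 2: localisation.} Fix $m>n$ and write $B=B_m^i$. We evaluate $B$ on states which are smooth at the larger scale $r_n$. Let $\chi_z$ be the translate to $z=(t,x)$ of a smooth cutoff at scale $r_m$, even in space and equal to $1$ on $Q_{\sqrt\ell r_m}$. With $x'$ the running space variable, define the states
\[
\mathbf e_0^z=(0,r_m^{-1},0),\qquad\mathbf e_l^z=\bigl(r_m^{-1}(x'-x)_l\chi_z,0,0\bigr)\quad(1\leqslant l\leqslant d),
\]
which are bounded in $\cS_m^\sw$. For $\Phi=(\varphi,\mu,\zeta)$ let
\begin{gather*}
\Phi^{(0)}=(\varphi(z),0,0),\qquad\Phi^{(1)}=r_m\mu\,\mathbf e_0^z+r_m\sum_{l\geqslant1}\partial_l\varphi(z)\mathbf e_l^z,\\
\Phi^{(2)}=\bigl(\chi_z[\varphi-\varphi(z)-\nabla\varphi(z)\cdot(x'-x)],0,\zeta\bigr).
\end{gather*}
By Taylor's formula and~\eqref{eq:scaling}, the linear map $\Phi\mapsto\Phi^{(j)}$ has norm $\lesssim(r_m/r_n)^j$ from $\cS_n^\sw$ to $\cS_m^\sw$. The sum of the three states agrees with $\Phi$ on $Q_{\sqrt\ell r_m}(z)$, so it gives the same value of $B$ at $z$. Introduce the random fields
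\[
\Gamma(c,z)=B(c,0,0)(z),\qquad\Gamma_l(c,z)=[\D B(c,0,0)\mathbf e_l^z](z).
\]
Expanding $B$ around $\Phi^{(0)}$ we get
\begin{equation}\label{eq:loc}
B(\Phi)=\Gamma(\varphi)+r_m\mu\,\Gamma_0(\varphi)+r_m\sum_{l\geqslant1}\partial_l\varphi\,\Gamma_l(\varphi)+\mathcal R(\Phi),
\end{equation}
where $\mathcal R(\Phi)(z)$ is the value at $z$ of
\begin{multline*}
\int_0^1(1-\tau)\D^2B(\Phi^{(0)}+\tau\Phi^{(1)})(\Phi^{(1)},\Phi^{(1)})\dd\tau\\
+\int_0^1\D B(\Phi^{(0)}+\Phi^{(1)}+\tau\Phi^{(2)})\Phi^{(2)}\dd\tau .
\end{multline*}
This expression and all its derivatives in $\Phi$ carry a factor $(r_m/r_n)^2$, uniformly in $z$. Since $\|v\|_{L^\infty}\leqslant r_m^{-2}\|v\|_{Y_m}$ and $\|v\|_{Y_n^-}\lesssim r_n^2\|v\|_{L^\infty}$, it follows from~\eqref{eq:B} that
\begin{equation}\label{eq:rem}
\mathcal R:\cS_n\to Y_n^-\quad\text{is}\quad O_m(r_m^{i\alpha}).
\end{equation}

\emph{Step 3: averaging.} Let $\Upsilon(z)$ be a derivative in $c$, of any order, of $\Gamma$ or of one of the $\Gamma_l$, taken at a point $c$ of a bounded set. This field is stationary, and it does not depend on time if $W$ does not. By~\eqref{eq:B} we have $\|\Upsilon\|_{L^\infty}=O_m(r_m^{i\alpha-2})$. Its value at $z$ depends only on $W$ within distance $Cr_m$ of $z$.

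The field $\Upsilon$ is also centred. For $\Gamma$ this is the choice~\eqref{eq:data}. For $\Gamma_l$, note that the reflection preserves the law of the data, fixes $(c,0,0)$ and sends $\mathbf e_l^0$ to $-\mathbf e_l^0$. So $\Gamma_l(c,0)$ has a symmetric law.

Let $n\leqslant j\leqslant m$ and let $\rho_j$ be the periodised kernel of $\pi_j$. Cut the torus into boxes $\square$ of size comparable to $r_m$. Then
\[
\pi_j\Upsilon(z)=\sum_\square\int_\square\rho_j(z-z')\Upsilon(z')\dd z' .
\]
The terms are centred, and they split into a bounded number of classes, each made of independent variables. The numbers $\int_\square|\rho_j(z-\cdot)|$ have bounded sum and are $\lesssim(r_m/r_j)^\fd$, so the sum of their squares is $\lesssim(r_m/r_j)^\fd$. For $p\geqslant2$ the Marcinkiewicz--Zygmund and Minkowski inequalities give
\begin{equation}\label{eq:CLT}
\|\pi_j\Upsilon(z)\|_{L^p(\Omega)}\lesssim r_m^{i\alpha-2-\kappa}(r_m/r_j)^{\fd/2}.
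\end{equation}
For $i=1$ we can do better. In this case $\Gamma=g(c)\xi_m$ and $\Gamma_l=0$. As $\cK_m$ has integral zero,
\[
\|\rho_j*\cK_m\|_{L^2}\lesssim\|\cK_m\|_{L^1}(r_m/r_j)r_j^{-\fd/2}\lesssim r_m^{\alpha-2}(r_m/r_j)^{1+\fd/2},
\]
so~\eqref{eq:CLT} holds with the exponent $1+\fd/2$ in place of $\fd/2$.

By Bernstein's inequality $\|\pi_j\Upsilon\|_{L^\infty}\lesssim r_j^{-\fd/p}\|\pi_j\Upsilon\|_{L^p}$, with $p$ large, the same moment bounds hold for $\|\pi_j\Upsilon\|_{L^\infty}$. For $j>m$ we simply use the bound on $\|\Upsilon\|_{L^\infty}$. Altogether
\begin{equation}\label{eq:Ups}
\|\Upsilon\|_{Y_n^-}=O_m\bigl(r_m^{i\alpha}(r_n/r_m)^{\nu_i}\bigr),
\end{equation}
where $\nu_1=(1-\fd/2)_+$ and $\nu_i=(2-\fd/2)_+$ for $i\geqslant2$.

\emph{Step 4: summation over scales.} We apply Lemma~\ref{l:comp} with $s=-2$ to the first three terms of~\eqref{eq:loc}. The factors $r_m\mu$ and $r_m\partial_l\varphi$ are bounded linear functions of $\Phi\in\cS_n^\sw$ for the norm $\|\cdot\|_{5/2,n}$, and so act boundedly on $Y_n^-$. With~\eqref{eq:rem} and~\eqref{eq:Ups} we find that
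\[
B_m^i:\cS_n\to Y_n^-\quad\text{is}\quad O_m\bigl(r_m^{i\alpha}(r_n/r_m)^{\nu_i}\bigr).
\]
By~\eqref{eq:range} we have $i\alpha>\nu_i$ for every $i\geqslant1$. Summing over $m>n$ shows that $A_n^i:\cS_n\to Y_n^-$ is $O_n(r_n^{i\alpha})$. Finally
\[
F_n^i=B_{n+1}^i+R_{n+1}A_{n+1}^i,\qquad V_n^i=G_nB_{n+1}^i+(G_n-G_{n+1})A_{n+1}^i .
\]
The norms at levels $n$ and $n+1$ are uniformly equivalent, so Lemma~\ref{l:param} and~\eqref{eq:B} complete the induction.
\end{proof}

\subsection{Convergence of the enhanced noise}

\begin{lemma}\label{l:decomp}
The kernel $\cK^\eps=\psi_\eps*\cK$ can be written as $\sum_{n\geqslant0}\cK_n^\eps$, with $\cK_n^\eps=0$ for $2^n\eps\geqslant2$, in such a way that, uniformly in $\eps\in(0,1]$:
\begin{enumerate}[\upshape(a)]
\item $(\cK_n^\eps)_{n\geqslant1}$ and $(r_n\partial_\eps\cK_n^\eps)_{n\geqslant1}$ are $\alpha$-admissible;
\item $\cK_0^\eps$ and $\partial_\eps\cK_0^\eps$ are bounded in the Schwartz space.
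\end{enumerate}
If $\tilde\cK_n^\eps$ comes from another mollifier, then $\eps^{-1}(\cK_n^\eps-\tilde\cK_n^\eps)$ obeys the same bounds as $\partial_\eps\cK_n^\eps$.
\end{lemma}

\begin{proof}
The Fourier transform of $\cK^\eps$ satisfies~\eqref{eq:symbol} uniformly in $\eps$, and decays rapidly beyond frequency $\eps^{-1}$. Let $\chi_n(z)=\chi(r_n^{-1}\cdot z)$, with $\chi\geqslant0$ a cutoff as in the proof of Lemma~\ref{l:param}. Since $q>-\fd$, the standard kernel estimates for symbols give
\[
|\partial^j\cK^\eps(z)|\lesssim(|z|+\eps)^{-\fd-q-|j|},\qquad|\langle\cK^\eps,\chi_n\rangle|\lesssim r_n^{-q},
\]
with rapid decay for $|z|\geqslant1$. The Fourier transforms of $\partial_\eps\cK^\eps$ and of $\eps^{-1}(\cK^\eps-\tilde\cK^\eps)$ have the form $\eps^{-1}\varrho(\eps\cdot\omega)\hat\cK(\omega)$, for a Schwartz function $\varrho$ vanishing at $0$. These kernels therefore obey the same estimates with $q+1$ in place of $q$.

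Let $\varsigma$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\cK^\eps_{\geqslant0}=\cK^\eps$,
\[
\cK^\eps_{\geqslant n}=\varsigma(2^n\eps)\,\chi_n\Bigl(\cK^\eps-\frac{\langle\cK^\eps,\chi_n\rangle}{\langle1,\chi_n\rangle}\Bigr)\quad(n\geqslant1),\qquad\cK_n^\eps=\cK^\eps_{\geqslant n}-\cK^\eps_{\geqslant n+1}.
\]
The conditions on support, parity and integral are clear. If $2^{n+1}\eps\leqslant1$, then $\cK^\eps$ enters $\cK_n^\eps$ only through its averages and its values where $|z|\gtrsim r_n$. Otherwise $\eps\gtrsim r_n$. In both cases the bounds follow, because $-\fd-q=\alpha-2-\fd/2$.
\end{proof}

Let $\Xi_n^{i,\eps}$ be the data~\eqref{eq:data} for the kernels $(\cK_n^\eps)_{n\geqslant1}$. We define
\begin{equation}\label{eq:h}
h^\eps=\sum_{n\geqslant1}\sum_{i=2}^N\Xi_n^{i,\eps},\qquad\Xi_0^\eps(c,z)=f^\eps(c)+g(c)\xi_0^\eps(z).
\end{equation}
Here $\xi_0^\eps=\cK_0^\eps*W$ is built from the original noise $W$ and, in the space--time case, multiplied by a time cutoff equal to $1$ on $[0,T]$. With these data,~\eqref{eq:det} is equation~\eqref{eq:approx} on $[0,T]$. We call $\bXi^\eps$ the corresponding enhanced noise.

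Unfolding~\eqref{eq:rec} and~\eqref{eq:Lambda} expresses $\Lambda_n^i(c,0,0)$ through finitely many derivatives of $E,G_m,R_m$ at $(c,0,0)$, in directions with $\mu=0$, and finitely many derivatives at $c$ of data of lower order. By induction, $h^\eps(c)$ depends on the coefficients only through finitely many derivatives of $a,b,g$ at $c$.

\begin{theorem}\label{th:conv}
For every $\beta<\alpha$ there is a weight $\sw$ such that, for every $k$, the variable $\sup_\eps\|\bXi^\eps\|_{\beta,k,\sw}$ has finite moments of all orders, and $\bXi^\eps$ is almost surely Cauchy for $\|\cdot\|_{\beta,k,\sw}$ as $\eps\to0$. The enhanced noises of two mollifiers have the same limit. The weight and the moment bounds are unchanged by translations of the coefficients.
\end{theorem}

\begin{proof}
For the component $\Xi_0^\eps$ all this follows from Lemma~\ref{l:decomp}(b), as soon as
\[
\sw_j\geqslant(j+1)\bigl(\|\partial^jg\|_{L^\infty}+\sup_\eps\|\partial^jf^\eps\|_{L^\infty}\bigr).
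\]
We omit this component from now on.

Choose $\kappa>0$ such that $\alpha-\kappa$ is larger than $\beta$ and satisfies~\eqref{eq:range}. For $\eps\neq\eps'$ put $\eta=|\eps-\eps'|^\kappa$. By Lemma~\ref{l:decomp}, the difference $\cK_n^{\eps'}-\cK_n^\eps$ satisfies~\eqref{eq:adm} with the additional factor $1\wedge(r_n^{-1}|\eps-\eps'|)\leqslant\eta r_n^{-\kappa}$. Thus the sequences
\[
\cK_n^\eps+\tau\eta^{-1}(\cK_n^{\eps'}-\cK_n^\eps),\qquad\tau\in[0,1],
\]
are uniformly $(\alpha-\kappa)$-admissible. Let $\bXi(\tau)$ be their enhanced noises. Apply Theorem~\ref{th:stoch}, and bound the supremum over $n$ by a sum. For a suitable weight we find that $\|\bXi(\tau)\|_{\beta,k,\sw}$ is bounded in every $L^p$, uniformly in $\tau,\eps,\eps'$.

By~\eqref{eq:rec},~\eqref{eq:Lambda} and~\eqref{eq:data}, each object of order $i$ is a polynomial in $\tau$ of degree at most $i$. Lagrange interpolation at $N+1$ fixed nodes therefore bounds the coefficients of the polynomial $\bXi(\tau)$. As $\bXi(0)=\bXi^\eps$ and $\bXi(\eta)=\bXi^{\eps'}$, we obtain
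\begin{equation}\label{eq:rate}
\bigl\|\,\|\bXi^\eps-\bXi^{\eps'}\|_{\beta,k,\sw}\bigr\|_{L^p(\Omega)}\lesssim|\eps-\eps'|^\kappa
\end{equation}
for every $p$. Locally in $\eps>0$ the functionals are continuous polynomials in finitely many data, so $\eps\mapsto\bXi^\eps$ is pathwise continuous on $(0,1]$. By Kolmogorov's criterion it is then H\"older continuous on $(0,1]$, with a norm which has all moments. For two mollifiers the same argument gives $\|\bXi^\eps-\tilde\bXi^\eps\|_{\beta,k,\sw}\lesssim\eps^\kappa$ in $L^p$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Fix $T$, $\beta\in(7/N,\alpha)$ and the weight of Theorem~\ref{th:conv}. We first bound the supremum of $u^\eps$, following~\cite{ES}. For $c\in\mathbb Z$ let $\bXi^{\eps,c}$ be the enhanced noise for the coefficients translated by $c$, and let
\[
Z_c=1+\sup_\eps\|\bXi^{\eps,c}\|_{\beta,k(1),\sw},\qquad Z_*=\sup_{c\in\mathbb Z}\,(1+|c|)^{-\beta/4}Z_c .
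\]
Each moment of $Z_c$ is bounded uniformly in $c$, so $Z_*$ has all moments.

Let $v$ be the solution of~\eqref{eq:det} started from the constant $c$ at a time $s$. Then $v-c$ solves the translated equation with zero initial condition. Our norms are invariant under time shifts, so Theorem~\ref{th:det}(i) applies to $v-c$, with $M=1$ and $U=0$, up to the first time at which $|v-c|$ reaches $1$. It shows that this does not happen before the time $s+\tau_c$, where
\[
\tau_c=(2CZ_c)^{-2/\beta}\geqslant(2CZ_*)^{-2/\beta}(1+|c|)^{-1/2}.
\]
By the comparison principle, $u^\eps(s)\leqslant c$ implies $u^\eps\leqslant c+1$ on $[s,s+\tau_c]\cap[0,T]$. Starting from $c_0=\lceil\|u_0^\eps\|_{L^\infty}\rceil$ and iterating $j$ times, we get $u^\eps\leqslant c_0+j$ up to the time
\[
T\wedge\bigl(j(c_0+j)^{-1/2}(2CZ_*)^{-2/\beta}\bigr).
\]
This time equals $T$ once $j\geqslant c_0$ and $j\geqslant2T^2(2CZ_*)^{4/\beta}$. The lower bound is obtained in the same way. Hence, for all $\eps$,
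\[
\|u^\eps\|_{L^\infty([0,T]\times\T^d)}\leqslant2\|u_0^\eps\|_{L^\infty}+M_T,\qquad M_T=3+2T^2(2CZ_*)^{4/\beta}.
\]

Almost surely this bound and the conclusions of Theorem~\ref{th:conv} hold simultaneously for all integers $T,k$ and all rational $\beta\in(7/N,\alpha)$. On this event, given the initial conditions, choose $\beta\geqslant\theta$ and a bound $M$ for all the $|u^\eps|$ on $[0,T]$, and take $k=k(M)$. Theorem~\ref{th:det}(ii) gives the uniform H\"older bounds, and Theorem~\ref{th:det}(iii) shows that $(u^\eps)$ is Cauchy for the supremum norm. Applied to two initial conditions, two mollifiers or two approximations of $(u_0,f)$, it gives the remaining statements. \qed

\section{White noise in two dimensions}\label{s:white}

From now on $d=2$ and $\xi$ is the space white noise with zero average. It satisfies~\eqref{eq:symbol} with $\alpha=1$: take $\hat\cK$ smooth, radial, zero at the origin and equal to $1$ for $|\omega|\geqslant1$.

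\subsection{The counterterm}

\begin{lemma}\label{l:explicit}
For this noise, the convergence in Theorem~\ref{th:main} holds with $h^\eps$ replaced by
\[
\bar h^\eps=\frac1{(2\pi)^2}\sum_{\omega\in\mathbb Z^2\setminus\{0\}}|\hat\psi(\eps\omega)|^2\Bigl(g^2\,\frac{\omega\cdot(a'-b)\omega}{(\omega\cdot a\omega)^2}-\frac{gg'}{\omega\cdot a\omega}\Bigr).
\]
\end{lemma}

For scalar $a$, $b=0$ and $g=1$ this is $\sigma_\eps a'/a^2$, as in~\eqref{eq:FG}.

\begin{proof}
It is enough to show that $h^\eps-\bar h^\eps$ is bounded and convergent in $C_b^\infty$, since it can then be absorbed in $f^\eps$. By~\eqref{eq:rate} with $\beta>2/3$, the part of~\eqref{eq:h} with $i\geqslant3$ converges. It remains to compute $h_2=\sum_n\Xi_n^{2,\eps}$.

Fix $c$ and use the notation of the proof of Lemma~\ref{l:trunc}. Define $\Phi_0=(c,0,0)$ and $\Phi_n=\Phi_{n-1}+\bV_n^{[\tau]}(\Phi_{n-1})$. Since $\Psi_n^{[\tau]}=O(\tau^{N+1})$, $F_J=0$ and $E(\Phi_0)=0$, we have $E(\Phi_J)=-F_0^{[\tau]}(\Phi_0)+O(\tau^3)$ as $\tau\to0$. On the other hand, with $\xi_*=\xi^\eps-\xi_0^\eps$,
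\[
\Phi_J=(c+\tau v_1+\tau^2v_2,\ 0,\ \tau g\xi_*+\tau^2h_2)+O(\tau^3)
\]
for some periodic, time independent functions $v_1,v_2$. Comparing powers of $\tau$, with all the coefficients evaluated at $c$, we find
\begin{gather*}
-a:\nabla^2v_1=g\xi_*-F_0^1(\Phi_0),\\
h_2=-a:\nabla^2v_2-v_1\,a':\nabla^2v_1-b:(\nabla v_1)^{\otimes2}-g'v_1\xi_*+F_0^2(\Phi_0).
\end{gather*}
Let $\langle\cdot\rangle$ denote the expectation of the average over $\T^2$. Integrating by parts,
\begin{equation}\label{eq:h2}
h_2=(a'-b):\langle(\nabla v_1)^{\otimes2}\rangle-g'\langle v_1\xi_*\rangle+\langle F_0^2(\Phi_0)\rangle .
\end{equation}
Since $\xi_*$ has zero average, we may subtract from $v_1$ its own average. Write $v_1=g\vartheta+y$, where $\vartheta$ has zero average and $-a:\nabla^2\vartheta=\xi^\eps$. Then $a:\nabla^2y=g\xi_0^\eps+F_0^1(\Phi_0)$.

As $\eps\to0$, the function $\vartheta$ converges in $L^2(\Omega;L^2)$. By~\eqref{eq:rate}, $y$ converges in $L^2(\Omega;H^2)$ and $\langle F_0^2(\Phi_0)\rangle$ converges. By translation of the coefficients, the same is true of all their derivatives in $c$, uniformly in $c$. After moving the derivatives onto $y$, we see that every term of~\eqref{eq:h2} which contains $y$ or $\xi_0^\eps$ converges in $C_b^\infty$. What is left is $g^2(a'-b):\langle(\nabla\vartheta)^{\otimes2}\rangle-gg'\langle\vartheta\xi^\eps\rangle=\bar h^\eps$.
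\end{proof}

\subsection{Coefficients of class $C^3$}

In this subsection $C^s$ denotes the Besov space $B^s_{\infty,\infty}$ in the space variable only, and $\vartheta^\eps=(-\Delta)^{-1}\xi^\eps$. We use the following results from~\cite[Sections~4 and~5]{FG}.
\begin{itemize}
\item Almost surely, for every $s<1$, the pair $(\vartheta^\eps,\vartheta^\eps\circ\Delta\vartheta^\eps+\sigma_\eps)$ is bounded and convergent in $C^s\times C^{2s-2}$, where $\circ$ is the resonant product.
\item For every $R$ there are $\tau>0$ and $C$, depending only on $R$, $\theta$, $\lambda$ and the bound on this pair, such that solutions of~\eqref{eq:FG} with $\|u^\eps(0)\|_{C^\theta}\leqslant R$ are bounded by $C$ in $C([0,\tau];C^\theta)\cap C^{\theta/2}([0,\tau];C^0)$. They converge in this space if $u^\eps(0)$ converges in $C^\theta$.
\end{itemize}
Since $\nabla\vartheta^\eps\circ\nabla\vartheta^\eps=\frac12\Delta(\vartheta^\eps\circ\vartheta^\eps)-\vartheta^\eps\circ\Delta\vartheta^\eps$, the first result and the paraproduct estimates show that $\Theta^\eps=|\nabla\vartheta^\eps|^2-\sigma_\eps$ is almost surely bounded in $C^{-1/4}$.

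\begin{proof}[Proof of Theorem~\ref{th:C3}]
The local result can be iterated up to time $T$ once we know that $\|u^\eps(t)\|_{C^\theta}$ is bounded uniformly in $\eps$ and $t\leqslant T$. For small $t$ this is given by the local result itself.

Apply the local result to $a(c+\cdot)$ with zero initial condition. It shows that the solution started from any constant $c$ stays within $C$ of $c$ for a time $\tau$, with $C,\tau$ independent of $c$ and $\eps$. By comparison, $u^\eps$ is uniformly bounded on $[0,T]$.

Let $\mathcal A$ be a primitive of $a$ and $w=\mathcal A(u^\eps)-\vartheta^\eps$. This function is uniformly bounded, and a direct computation gives, dropping $\eps$,
\begin{equation}\label{eq:w}
\partial_tw-\nabla\cdot(a(u)\nabla w)=-\frac{a'(u)}{a(u)}\bigl(\Theta+3\nabla\vartheta\cdot\nabla w+2|\nabla w|^2\bigr).
\end{equation}
Let $[\cdot]_s$ be the spatial H\"older seminorm. Since $u=\mathcal A^{-1}(\vartheta+w)$, it is enough to bound $\sup_{t\leqslant T}t^{3/4}[\nabla w(t)]_{1/2}$ uniformly in $\eps$.

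Suppose that this quantity diverges along a sequence $\eps_j$. Let $s_j$ be a time at which the supremum is attained, $x_j$ a maximum point of $|\nabla w(s_j)|$, and $\rho_j=[\nabla w(s_j)]_{1/2}^{-2/3}$. Then $s_j/\rho_j^2\to\infty$ and $\rho_j\to0$. Set
\begin{gather*}
w_j(t,x)=w(s_j+\rho_j^2t,x_j+\rho_jx),\\
\vartheta_j(x)=\vartheta(x_j+\rho_jx),\qquad\Theta_j(x)=\rho_j^2\Theta(x_j+\rho_jx).
\end{gather*}
These functions solve~\eqref{eq:w} with $u_j=\mathcal A^{-1}(\vartheta_j+w_j)$. For $-s_j/(2\rho_j^2)\leqslant t\leqslant0$ the functions $w_j(t)$ are bounded in $C^{3/2}(\R^2)$, and $[\nabla w_j(0)]_{1/2}=1$. Moreover $\vartheta_j$ is bounded, $[\vartheta_j]_{3/4}\to0$, and $\nabla\vartheta_j,\Theta_j\to0$ in $C^{-1/4}(\R^2)$.

It follows that $a(u_j)$ is bounded in $L^\infty C^{3/4}$, that the right hand side of~\eqref{eq:w} is bounded in $L^\infty C^{-1/4}$, and that its first two terms tend to zero in this space. Every element of $C^{-1/4}$ has the form $f_0+\nabla\cdot f_1$ with $f_0,f_1\in C^{3/4}$. So Lemma~\ref{l:linear}(c) shows that $w_j$ and $\nabla w_j$ are bounded in $\CC^{3/4}([-R,0]\times\R^2)$ for every $R$. By interpolation
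\[
1=[\nabla w_j(0)]_{1/2}\lesssim\|\nabla w_j(0)\|_{L^\infty}^{1/3}[\nabla w_j(0)]_{3/4}^{2/3},
\]
hence $|\nabla w_j(0,0)|$ is bounded away from zero.

Along a subsequence $w_j$ and $\nabla w_j$ converge locally uniformly, and $\vartheta_j$ tends locally uniformly to a constant $\bar c$. The limit $\bar w$ is bounded and not constant, and its gradient is bounded. With $\bar u=\mathcal A^{-1}(\bar c+\bar w)$, it is a weak solution on $(-\infty,0]\times\R^2$ of
\[
\partial_t\bar w-\nabla\cdot(a(\bar u)\nabla\bar w)=-2\frac{a'(\bar u)}{a(\bar u)}|\nabla\bar w|^2 .
\]
Let $v=\int_0^{\bar u}\dd c/a(c)$. As a function of $\bar w$, its first two derivatives are $a(\bar u)^{-2}$ and $-2a'(\bar u)a(\bar u)^{-4}$. The chain rule gives $\partial_tv=\nabla\cdot(a(\bar u)\nabla v)$. By Lemma~\ref{l:linear}(d), $v$ is constant, which is a contradiction.
\end{proof}

\appendix
\section{Besov spaces and parabolic estimates}\label{s:app}

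We use the following standard properties of the spaces $\CC^s$; see~\cite{BCD} for the isotropic case, whose proofs carry over to the parabolic scaling. The product is bounded from $\CC^s\times\CC^{s'}$ to $\CC^{s\wedge s'}$ if $s+s'>0$. For $s<0$ the norm is equivalent to $\sup_{j\geqslant0}2^{js}\|\pi_jv\|_{L^\infty}$. Convolution with a truncated heat kernel, or with any of its derivatives in the diffusion matrix, maps $\CC^s$ to $\CC^{s+2}$, uniformly over compact sets of positive matrices. H\"older functions on a time slab of thickness at least $1/4$ extend to $\R^{1+d}$ with a uniform bound on the norm.

\begin{lemma}[Linear estimates]\label{l:linear}
Let $\mathsf a(z)$ be a measurable symmetric matrix with $\lambda\leqslant\mathsf a\leqslant\lambda^{-1}$, and let $\mathscr L=\partial_t-\mathsf a:\nabla^2$.
\begin{enumerate}[\upshape(a)]
\item \textup{(Schauder~\cite{LSU})} Let $s>0$ not be an integer and $\mathsf a,p_0,p_1\in\CC^s(Q_1)$. Then for $v\in\CC^{s+2}(Q_1)$,
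\[
\|v\|_{\CC^{s+2}(Q_{1/2})}\lesssim\|v\|_{L^\infty(Q_1)}+\|\mathscr Lv-p_1\cdot\nabla v-p_0v\|_{\CC^s(Q_1)} .
\]
\item \textup{(Weak Harnack inequality~\cite{KS},~\cite[Chapter~VII]{Li})} There is $p>0$ such that, if $v\geqslant0$ satisfies classically $\mathscr Lv\geqslant-F$ in $Q_r$ for a constant $F\geqslant0$, then
\[
\Bigl(r^{-d-2}\int_{(-r^2/2,-r^2/4)\times B_{r/4}}v^p\Bigr)^{1/p}\lesssim\inf_{Q_{r/4}}v+r^2F .
\]
\item \textup{(\cite{DZ})} Let $0<s<1$ and let $v$ be a bounded weak solution of $\partial_tv-\nabla\cdot(\mathsf a\nabla v)=f_0+\nabla\cdot f_1$ in $Q_1$, with $\mathsf a,f_0,f_1\in L^\infty_tC^s_x$. Then $v$ and $\nabla v$ are bounded in $\CC^s(Q_{1/2})$ in terms of $\lambda$, $\|v\|_{L^\infty}$ and the norms of $\mathsf a,f_0,f_1$.
\item \textup{(Nash)} Bounded weak solutions of $\partial_tv=\nabla\cdot(\mathsf a\nabla v)$ on $(-\infty,0]\times\R^d$ are constant. This follows by scaling from the interior H\"older estimate~\cite[Chapter~III]{LSU}.
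\end{enumerate}
\end{lemma}

The next estimate is also classical. We include a proof because it is the only place in the proof of Theorem~\ref{th:main} where large oscillations are dealt with.

\begin{lemma}\label{l:KS}
Let $\varphi\in\CC^{7/2}(Q_1)$ satisfy $|\varphi|\leqslant M$ and $\|\cN\varphi\|_{\CC^{3/2}(Q_1)}\leqslant1$. Then
\[
\|\varphi-\varphi(0)\|_{\CC^{7/2}(Q_{1/2})}\leqslant C(M)\Bigl(\osc_{Q_1}\varphi+\|\cN\varphi\|_{\CC^{3/2}(Q_1)}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathscr L=\partial_t-a(\varphi):\nabla^2$ and choose $\varkappa>0$ with $-\varkappa a\leqslant b\leqslant\varkappa a$. On a cylinder $Q_r(z)\subset Q_1$ let $y$ be either $\varphi-\inf\varphi$ or $\sup\varphi-\varphi$, and let $v=1-\exp(-\varkappa y)$. Then $v$ is comparable to $y$, with constants depending on $M$, and
\[
\mathscr Lv=\varkappa\exp(-\varkappa y)\bigl(\mathscr Ly+\varkappa\,a(\varphi):(\nabla y)^{\otimes2}\bigr)\geqslant-\varkappa .
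\]
Apply Lemma~\ref{l:linear}(b) to both choices of $y$. Since they add up to $\osc_{Q_r(z)}\varphi$, we get
\[
\osc_{Q_r(z)}\varphi\leqslant C\Bigl(\osc_{Q_r(z)}\varphi-\osc_{Q_{r/4}(z)}\varphi+r^2\Bigr).
\]
By iteration $\|\varphi\|_{\CC^s(Q_{9/10})}\leqslant C$ for some $s=s(M)\in(0,1/2)$.

Let $m(r)=1+\|\varphi\|_{\CC^{2+s}(Q_r)}$ for $4/5\leqslant r\leqslant9/10$. Interpolation between $\CC^s$ and $\CC^{2+s}$ gives $\|\nabla\varphi\|_{L^\infty(Q_r)}\lesssim m(r)^{(1-s)/2}$ and $\|\nabla\varphi\|_{\CC^s(Q_r)}\lesssim m(r)^{1/2}$. Hence $\|\mathscr L\varphi\|_{\CC^s(Q_r)}\lesssim m(r)^{1-s/2}$. By Lemma~\ref{l:linear}(a), rescaled, and Young's inequality, for $r<r'$,
\[
m(r)\leqslant C(r'-r)^{-C}m(r')^{1-s/2}\leqslant\tfrac12m(r')+C(r'-r)^{-C}.
\]
Since $m$ is bounded, the usual iteration over radii gives $m(4/5)\leqslant C$. One more application of the Schauder estimate bounds $\varphi$ in $\CC^{3+s}(Q_{7/10})$. Now $v=\varphi-\varphi(0)$ solves the linear equation $\mathscr Lv-(b(\varphi)\nabla\varphi)\cdot\nabla v=\cN\varphi$, whose coefficients are bounded in $\CC^{3/2}(Q_{7/10})$. Lemma~\ref{l:linear}(a) gives the claim.
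\end{proof}

Finally, for fixed $\eps$ the equations~\eqref{eq:FG} and~\eqref{eq:approx} have global classical solutions: the maximum principle bounds them on finite time intervals, and the estimates above bound their derivatives (see also~\cite{LSU,Li}). The difference of two classical solutions solves a linear parabolic equation with bounded coefficients, so ordered initial conditions give ordered solutions. This is the comparison principle used in the text.

\begin{thebibliography}{99}

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{BDH} I.~Bailleul, A.~Debussche and M.~Hofmanov\'a, \emph{Quasilinear generalized parabolic Anderson model equation}, Stoch. PDE Anal. Comp. 7 (2019), 40--63.

\bibitem{BHK} I.~Bailleul, M.~Hoshino and S.~Kusuoka, \emph{Regularity structures for quasilinear singular SPDEs}, arXiv:2209.05025.

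\bibitem{BD} Y.~Bruned and V.~Dotsenko, \emph{Chain rule symmetry for singular SPDEs}, arXiv:2403.17066.

\bibitem{BGN} Y.~Bruned, M.~Gerencs\'er and U.~Nadeem, \emph{Quasi-generalised KPZ equation}, arXiv:2401.13620.

\bibitem{BGM} D.~Brydges, G.~Guadagni and P.~K.~Mitter, \emph{Finite range decomposition of Gaussian processes}, J. Stat. Phys. 115 (2004).

\bibitem{CF} A.~Chandra and L.~Ferdinand, \emph{A flow approach to the generalized KPZ equation}, preprint, 2024.

\bibitem{CH} A.~Chandra and M.~Hairer, \emph{An analytic BPHZ theorem for regularity structures}, arXiv:1612.08138.

\bibitem{CFW} A.~Chandra, G.~de Lima Feltes and H.~Weber, \emph{A priori bounds for 2-d generalised parabolic Anderson model}, arXiv:2402.05544.

\bibitem{DZ} H.~Dong and H.~Zhang, \emph{The Schauder estimates for higher-order parabolic systems with time irregular coefficients}, arXiv:1307.5013.

\bibitem{Du} P.~Duch, \emph{Flow equation approach to singular stochastic PDEs}, arXiv:2109.11380.

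\bibitem{ES} S.~Esquivel and F.~Schwarzfischer, \emph{A priori bounds for the generalized parabolic Anderson model in the full subcritical regime}, arXiv:2608.22911.

\bibitem{FX} T.~Funaki and B.~Xie, \emph{Global solvability and convergence to stationary solutions in singular quasilinear stochastic PDEs}, arXiv:2106.01102.

\bibitem{FG} M.~Furlan and M.~Gubinelli, \emph{Paracontrolled quasilinear SPDEs}, Ann. Probab. 47 (2019).

\bibitem{Ge} M.~Gerencs\'er, \emph{Nondivergence form quasilinear heat equations driven by space-time white noise}, arXiv:1902.07635.

\bibitem{GH} M.~Gerencs\'er and M.~Hairer, \emph{A solution theory for quasilinear singular SPDEs}, arXiv:1712.01881.

\bibitem{GHs} M.~Gerencs\'er and Y.-S.~Hsu, \emph{Variance renormalisation in regularity structures -- the case of $2d$ gPAM}, arXiv:2602.17369.

\bibitem{KS} N.~V.~Krylov and M.~V.~Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Math. USSR Izv. 16 (1981).

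\bibitem{Ku} A.~Kupiainen, \emph{Renormalization group and stochastic PDE's}, arXiv:1410.3094.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{Li} G.~M.~Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis, \emph{A diagram-free approach to the stochastic estimates in regularity structures}, Invent. Math. 237 (2024).

\bibitem{OSSW} F.~Otto, J.~Sauer, S.~Smith and H.~Weber, \emph{A priori bounds for quasi-linear SPDEs in the full sub-critical regime}, arXiv:2103.11039.

\bibitem{OW} F.~Otto and H.~Weber, \emph{Quasilinear SPDEs via rough paths}, arXiv:1605.09744.

\bibitem{SS} J.~Sauer and R.~Steele, \emph{Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime}, arXiv:2609.09096.

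\bibitem{SZZ} H.~Shen, R.~Zhu and X.~Zhu, \emph{Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus}, preprint, 2024.

\end{thebibliography}

\end{document}
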